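\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\def\mC{\mathbb C}\def\mP{\mathbb P}\def\mQ{\mathbb Q}\def\mZ{\mathbb Z}
\def\sA{\mathcal A}\def\sB{\mathcal B}\def\sD{\mathcal D}\def\sN{\mathcal N}
\def\sO{\mathcal O}\def\sP{\mathcal P}
\def\bX{\overline X}\def\bE{\overline E}\def\bD{\overline{\mathcal D}}
\def\bA{\overline{\mathcal A}}\def\bZ{\overline Z}\def\bm{\overline m}
\def\bs{\overline\sigma}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\coh}{coh}

\begin{document}

\title[Stability spaces modulo autoequivalences]{Calabi--Yau Manifolds whose Stability Spaces are Disconnected modulo Autoequivalences}
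\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k\geq2$ and consider the cone over $\mP^k\times\mP^k$ whose vertex is a line. A very general hypersurface of degree $k+3$ in this cone has a small resolution $X$, which is a Calabi--Yau manifold of dimension $2k+1$. We prove that the autoequivalences of $\sD^b(X)$ do not act transitively on the connected components of the space of Bridgeland stability conditions. The number of orbits is at least the number of partitions of a set of $k+3$ elements, hence at least $52$ in dimension five. In particular, $X$ carries stability conditions which cannot be joined to a large volume stability condition, even after applying an arbitrary autoequivalence.
\end{abstract}

\maketitle

\section{Introduction}

While studying the mirror family of the three-dimensional Reye congruence, Hosono and Takagi found a second Calabi--Yau threefold, the double quintic symmetroid, with the same mirror family \cite{HT1}. They proposed homological projective duality as the link between the two \cite{HT2}, and proved that the two threefolds are derived equivalent \cite{HT3}. Rennemo later obtained a duality of this kind in all dimensions \cite{Re}.

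Behind these works lies a general picture. The derived category of a Calabi--Yau manifold $X$ should come with one connected K\"ahler moduli space. The Fourier--Mukai partners of $X$ should be large volume limits of this space, and its loops should act as autoequivalences. Bridgeland proposed to look for this space in the quotient
\begin{equation}\label{eq:quot}
\Aut\sD^b(X)\backslash\Stab(X)
\end{equation}
of the space of stability conditions, taken modulo rescaling \cite{Br3}.

It has recently become possible to test this picture. Li constructed stability conditions on every smooth projective variety \cite{Li} (see also \cite{L+}). Nordskova then showed that $\Stab(X)$ has infinitely many connected components for a very general quintic threefold \cite{No}. Ouchi and Yoshida obtained the same for general complete intersection Calabi--Yau threefolds and other varieties, and showed that even geometric stability conditions may lie in different components \cite{OY}. Disconnectedness of $\Stab(X)$ is still compatible with the picture above, provided that the autoequivalences permute the components transitively. The question which remains is thus whether the quotient \eqref{eq:quot} is connected. To our knowledge, no Calabi--Yau manifold was known for which it is not.

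In this article we show that the answer is negative in every odd dimension $\geq5$. Our starting point is a singularity met in \cite[\S5]{HT2}: the double symmetroid is singular along a locus whose general point has the exceptional fiber $\mP^2\times\mP^2$. We consider Calabi--Yau manifolds $X$ of dimension $2k+1$ with a contraction $f\colon X\to\bX$ to a variety having $r=k+3$ singular points, each of which is a cone over $\mP^k\times\mP^k$. For every $a\in\mZ^r$ we construct a stability condition $\sigma_a$ on $X$ (\textbf{Theorem \ref{thm:stab}}). It combines a stability condition on $\bX$ with a $t$-structure on the kernel of $f_*$, where the latter is shifted by $2a_i$ over the $i$-th singular point. We then prove that the component of \eqref{eq:quot} containing $\sigma_a$ remembers which of the integers $a_i$ are equal (\textbf{Theorem \ref{thm:main}}). Hence \emph{the quotient \eqref{eq:quot} has at least as many connected components as a set of $r$ elements has partitions, and all but possibly one of the components so obtained contain no large volume stability condition}.

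The reason is a fact of commutative algebra. If an autoequivalence realized one of our shifts, then the residue field at the corresponding singular point would have bounded Betti numbers (\textbf{Proposition \ref{prop:rigid}}). This happens only for hypersurface singularities. For the same reason our method says nothing about threefolds, and we leave the question open in that case.

Several ingredients come from earlier work. Our $t$-structures are modeled on the gluing of \cite{BBD} and on perverse coherent sheaves \cite{Br1}, and the approximations used to construct them resemble simple-minded reduction \cite{CP}. Stability conditions near a contraction were studied in \cite{To}, and stability conditions with nearly massless objects in \cite{BPPW}. The polygon argument in Subsection \ref{sub:stab} follows an idea of \cite{Ba}. It is well known that a numerically trivial symmetry fixing one stability condition fixes its whole component (see for example \cite{Hu2}), and we claim no novelty for the use of symmetries to separate components. What is new is the family $\sigma_a$ and the proof that no autoequivalence compensates for its asymmetry.

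The paper is organized as follows. Section \ref{sec:prelim} collects the facts on stability conditions which we use. In Section \ref{sec:geom} we introduce $X$ and describe the kernel of $f_*$. In Section \ref{sec:stab} we construct $\sigma_a$. In Section \ref{sec:comp} we attach to each component of \eqref{eq:quot} a set of automorphisms of $\mC$, and compute it for $\sigma_a$.

\medskip
\noindent\textbf{Notation:} Varieties are defined over $\mC$, and $\mP(V)$ is the space of lines in $V$. Functors between derived categories are derived. For a smooth projective variety $X$ we write:
\begin{itemize}
\item $N(X)$: the numerical Grothendieck group.
\item $\Aut\sD^b(X)$: the group of $\mC$-linear exact autoequivalences.
\item $\Hom^t(E,F):=\Hom(E,F[t])$ and $\Hom^\bullet:=\bigoplus_t\Hom^t$.
\end{itemize}
An exact autoequivalence is \emph{numerically trivial} if it preserves the class in $N(X)$ of every object.

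\section{Preliminaries}\label{sec:prelim}

\subsection{The space of stability conditions}
We refer to \cite{Br2,MS} for the basic theory. For a stability condition $\sigma=(Z,\sP)$, the \emph{mass} $m(E)$ is the sum of $|Z(A)|$ over the Harder--Narasimhan (HN) factors $A$ of $E$. For a smooth projective variety $X$, we denote by $\Stab(X)$ the complex manifold of stability conditions on $\sD^b(X)$ whose central charges factor through $N(X)$ and which satisfy the support property with respect to $N(X)$.

\begin{lem}\label{lem:fixed}
Let $\Theta$ be a numerically trivial exact autoequivalence of $\sD^b(X)$, not necessarily $\mC$-linear. Its fixed locus in $\Stab(X)$ is a union of connected components.
\end{lem}

\begin{proof}
Let $d$ be the distance between slicings. Two stability conditions with equal central charges and $d<1$ coincide \cite[Lemma 6.4]{Br2}. The functor $\Theta$ preserves $d$ and all central charges. If $\Theta\sigma=\sigma$ and $d(\sigma,\tau)<\frac12$, then $d(\tau,\Theta\tau)<1$ and so $\Theta\tau=\tau$. Thus the fixed locus is open and closed.
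\end{proof}

\begin{defn}
A \emph{Calabi--Yau manifold} is a smooth projective variety $X$ with trivial canonical bundle and $h^i(\sO_X)=0$ for $0<i<\dim X$.
\end{defn}

\subsection{Large volume stability conditions}
Let $Y\subset\mP^N$ be a closed subscheme, possibly singular. For $E\in\sD^b(Y)$, we call $\chi(E(t))$ the Hilbert polynomial of $E$, and we set
\[
|E|:=\sum_{b=0}^N\dim H^\bullet(Y,E(b)).
\]

\begin{thm}[\cite{Li,L+}]\label{thm:Li}
Suppose that $Y\subset\mP^N$ is defined over a subfield $K\subset\mC$. There is a stability condition $\sigma_Y=(Z,\sP)$ on $\sD^b(Y)$, with heart $\sA=\sP((0,1])$, having the following properties:
\begin{enumerate}
\item $Z(E)$ is a linear function of the Hilbert polynomial of $E$ with values in $\mQ+\sqrt{-1}\,\mQ$. Skyscraper sheaves lie in $\sP(1)$, and $\sA$ is noetherian.
\item $\sP(1)\otimes\sO(-1)\subset\sA$.
\item There are constants $c$ and $C$ such that each $E\in\sA$ has its cohomology sheaves in degrees $[-c,c]$ and satisfies $|E|\leq C\,m(E)$.
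\item $\sigma_Y$ is invariant under $\Aut(\mC/K)$.
\end{enumerate}
\end{thm}

\begin{proof}
We explain how to read this from the references. Li descends a stability condition with rational central charge from the $N$-th power of an elliptic curve to its quotient $\mP^N$. An object on $Y$ is then declared semistable of phase $\phi$ if its direct image on $\mP^N$ is. For sufficiently large volume this defines a stability condition, by \cite{Li} for smooth $Y$ and by \cite{L+} in general.

Property (1) holds by construction; the heart is noetherian because $Z$ has discrete image \cite[Proposition 5.0.1]{AP}. The Bayer property and the restriction property of \cite{Li} give $\sP(\phi)\otimes\sO(-1)\subset\sP((\phi-1,\phi])$, hence (2).

For (3), regard $E\in\sA$ as an object on $\mP^N$. The HN filtrations of finitely many line bundles, together with Serre duality, confine the degrees $t$ with $H^t(E(b))\neq0$, $0\leq b\leq N$, to a range independent of $E$. The first assertion then follows from Beilinson's spectral sequence. The second follows from the mass-Hom bound of \cite{L+}: for each $A\in\sD^b(\mP^N)$ there is a constant $C_A$ with $\dim\Hom(A,E)\leq C_A\,m(E)$ for all $E$.

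For (4), choose the elliptic curve over $\mQ$. The stability condition on its $N$-th power is determined by the central charge and the phase of the skyscraper sheaves \cite[\S5]{Li}, so it is invariant under $\Aut(\mC)$. The remaining steps use only morphisms defined over $K$.
\end{proof}

We call the stability conditions so constructed \emph{large volume stability conditions}. If $Y$ is smooth, they belong to $\Stab(Y)$ \cite{Ch}.

\begin{lem}\label{lem:points}
The objects of $\sP(1)$ with Hilbert polynomial $1$ are exactly the skyscraper sheaves, and they are stable.
\end{lem}

\begin{proof}
Let $E$ be such an object, and let $0\to E'\to E\to E''\to0$ be exact in $\sP(1)$ with $E'\neq0$. By (2), $E'(-1)$ and $E''(-1)$ lie in $\sA$. Their central charges add up to the real number $Z(E(-1))=Z(E)$, so both lie in $\sP(1)$. By induction, $E'(-t)\in\sP(1)$ and $m(E'(-t))\leq m(E)$ for all $t\geq0$. By (3), $\dim H^\bullet(E'(-t))$ is bounded. By Serre duality and Serre vanishing on $\mP^N$, the support of $E'$ is finite.

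Sheaves of finite length lie in $\sP(1)$, so the standard truncations give the HN filtration of $E'$. Hence $E'$ is a sheaf of finite length. Taking $E'=E$ shows that $E$ is a skyscraper sheaf. For general $E'$ we get $m(E')\geq m(E)$, so $E'=E$.
\end{proof}

\section{The geometry of the Calabi--Yau manifold $X$}\label{sec:geom}

\emph{From now on we fix $k\geq2$ and set $n=2k+1$, $r=k+3$.}

\subsection{Hypersurfaces in the cone over $\mP^k\times\mP^k$}
Let $V=W=\mC^{k+1}$ and $\mP^N=\mP(V\otimes W\oplus\mC^2)$. Let $\mathscr C\subset\mP^N$ be the cone over the Segre variety $\mP(V)\times\mP(W)$ with vertex the line $\ell=\mP(\mC^2)$. It is resolved by
\[
\mathscr Z:=\mP_{\mP(V)}\bigl(\sO(-1)\otimes W\oplus\sO\otimes\mC^2\bigr)\subset\mP(V)\times\mP^N.
\]
We write $L$ and $H$ for the pull-backs of $\sO_{\mP(V)}(1)$ and $\sO_{\mP^N}(1)$.

Let $F$ be a form of degree $r$ on $\mP^N$ whose coefficients are algebraically independent over $\mQ$, and let $K$ be the field they generate. Set
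\[
\bX:=\mathscr C\cap\{F=0\},\qquad \bX\cap\ell=\{o_1,\dots,o_r\}.
\]
Let $X\subset\mathscr Z$ be the inverse image of $\bX$ and $f\colon X\to\bX$ the projection. We put $P_i:=f^{-1}(o_i)=\mP(V)\times\{o_i\}$ and $U:=X\setminus\bigcup_iP_i$.

\begin{prop}\label{prop:X}
\begin{enumerate}
\item $X$ is a Calabi--Yau manifold of dimension $n$, and $f$ is an open immersion on $U$. \'Etale locally at $o_i$, $f$ is the contraction of the total space of $\sO_{\mP^k}(-1)^{\oplus(k+1)}$ onto the affine cone over $\mP^k\times\mP^k$.
\item $N(X)\otimes\mQ$ is spanned by the classes of the line bundles $L^p\otimes H^q$.
\item An automorphism of $X$ which preserves the numerical classes of $L$ and $H$ preserves each $P_i$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The relative Euler sequence gives $\omega_{\mathscr Z}=H^{-r}$. So $X$ is an anticanonical divisor in a smooth rational variety, and it is smooth by the Bertini theorem. This gives the first claim. Near $o_i$, $\mathscr C$ is the product of the affine cone with a line, and $F|_\ell$ has a simple zero. So the projection of $\bX$ to the affine cone is \'etale at $o_i$.

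(2) The morphism $\mathscr Z\to\mathscr C$ is small, since its exceptional fibers are $\mP^k$'s over a line and $\dim\mathscr Z=2k+2$. By the weak Lefschetz theorem for semismall maps \cite[\S2.1]{dCM}, $H^i(\mathscr Z,\mQ)\to H^i(X,\mQ)$ is bijective for $i<n$. Since $n$ is odd, the hard Lefschetz theorem for $L\otimes H$ shows that $c_1(L)$ and $c_1(H)$ generate $H^{\mathrm{even}}(X,\mQ)$.

(3) Such an automorphism $\psi$ permutes the $P_i$, and also permutes the fibers of $X\to\mP(V)$. A general fiber $X_v$ is a smooth hypersurface in $\mP(v\otimes W\oplus\mC^2)$ of dimension $k+1\geq3$, so its Picard group is generated by $H$. Hence $\psi\colon X_v\to\psi(X_v)$ is the restriction of a linear map. Each fiber meets $P_i$ in the point $o_i\in\ell$. So the permutation of the $P_i$ is induced by an automorphism of $\ell$ preserving $\{o_1,\dots,o_r\}$. A general set of $r\geq5$ points on a line has no nontrivial symmetry.
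\end{proof}

\subsection{The Galois action}\label{sub:galois}
Set $\Gamma:=\Aut(\mC/K)$. Since $f$, $L$ and $H$ are defined over $K$, each $g\in\Gamma$ induces semilinear exact autoequivalences $g_*$ of $\sD^b(X)$ and $\sD^b(\bX)$, which commute with $f_*$ and fix $L$ and $H$. By Proposition \ref{prop:X} (2), $g_*$ is numerically trivial on $X$. On the other hand, $\Gamma$ permutes $o_1,\dots,o_r$ through the full symmetric group $\mathfrak S_r$, since $F|_\ell$ is the generic binary form. We let $\Gamma$ act on $\mZ^r$ accordingly.

\subsection{The kernel of $f_*$}\label{sub:kernel}
We abbreviate $\sD:=\sD^b(X)$ and $\bD:=\sD^b(\bX)$. Consider
\[
T:=\sO_X\oplus L\oplus\dots\oplus L^k,\qquad\Lambda:=f_*\mathcal End(T).
\]
By Proposition \ref{prop:X} (1), $R^if_*L^p=0$ for $i>0$ and $p\geq-k$. By Beilinson's theorem on $\mP(V)$, $T$ is a generator locally over $\bX$. Hence we have the tilting equivalence \cite[Theorem 7.6]{HV}
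\[
\mu:=f_*\mathcal Hom(T,-)\colon\sD\xrightarrow{\ \sim\ }\sD^b(\coh\Lambda).
\]
If $e\in\Lambda$ is the idempotent of the summand $\sO_X$, then $e\Lambda e=\sO_{\bX}$ and $f_*E=\mu(E)e$.

Let $\sN_i\subset\sD$ be the triangulated subcategory generated by $\sO_{P_i}(-1),\dots,\sO_{P_i}(-k)$. These subcategories are mutually orthogonal, and we set $\sN:=\bigoplus_i\sN_i$.

\begin{prop}\label{prop:verdier}
The kernel of $f_*$ is $\sN$, and $f_*$ induces an equivalence $\sD/\sN\simeq\bD$.
\end{prop}

\begin{proof}
The exact functor $M\mapsto Me$ has the fully faithful left adjoint $-\otimes e\Lambda$. So it presents $\coh\bX$ as the quotient of $\coh\Lambda$ by the Serre subcategory of modules killed by $e$. By \cite[Theorem 3.2]{Mi}, $\bD$ is the Verdier quotient of $\sD^b(\coh\Lambda)$ by the complexes whose cohomology is killed by $e$.

Modules killed by $e$ are supported at the points $o_i$, hence have finite length. There are $k+1$ simple modules at $o_i$, one for each summand of $T$. By Bott's formula they are $\mu(\Omega^j_{P_i}(j)[j])$ for $0\leq j\leq k$, and $e$ kills exactly those with $j\geq1$. Finally, $\Omega^1(1),\dots,\Omega^k(k)$ and $\sO(-1),\dots,\sO(-k)$ generate the same subcategory $\sO^\perp$ of $\sD^b(\mP^k)$.
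\end{proof}

For $a=(a_1,\dots,a_r)\in\mZ^r$ we define
\[
S_{ij}=S_{ij}(a):=\sO_{P_i}(-j)[j+2a_i]\qquad(1\leq i\leq r,\ 1\leq j\leq k).
\]

\begin{lem}\label{lem:simple}
For $t\leq1$, the group $\Hom^t(S_{i'j'},S_{ij})$ vanishes except for
\[
\Hom^0(S_{ij},S_{ij})=\mC,\qquad\Hom^1(S_{i,j+1},S_{ij})\neq0.
\]
\end{lem}

\begin{proof}
We may assume that $i=i'$. Put $d=j'-j$. The local-to-global spectral sequence has the terms $H^p(\mP^k,\sO(d-q))\otimes\wedge^qW$, which contribute in degree $t=d+p+q$. A nonzero term with $p=k$ has $q\geq k+1+d$, so $t\geq2k+1+2d\geq3$. A nonzero term with $p=0$ has $d\geq q\geq0$, and then $t\leq1$ only for $(d,q)=(0,0)$ and $(1,0)$.
\end{proof}

By this lemma, the extension closure $\sB$ of the objects $S_{ij}$ is the heart of a bounded $t$-structure $(\sN^{\leq0},\sN^{\geq0})$ on $\sN$. It has finite length, and the $S_{ij}$ are its simple objects \cite{Al}. Moreover, each $B\in\sB$ has a filtration
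\begin{equation}\label{eq:filt}
0=B_0\subset B_1\subset\dots\subset B_k=B,\qquad B_j/B_{j-1}\simeq\bigoplus_iS_{ij}^{\oplus m_{ij}}.
\end{equation}

The functions $j\mapsto\chi(\sO_{\mP^k}(p-j))$, $p\in\mZ$, span the polynomials of degree $\leq k$. So we may fix a finite rational combination
\[
w(E):=\sum_pc_p\,\chi(E\otimes L^p)\quad\text{with}\quad w(\sO_{P_i}(-j))=(-1)^j\quad(1\leq j\leq k).
\]
Then $w(S_{ij}(a))=1$ for all $i$, $j$ and $a$. Thus one and the same linear form $w$ on $N(X)$ computes the length on $\sB$ for every $a$. This is why we allow only even shifts.

\section{The stability conditions $\sigma_a$ on $X$}\label{sec:stab}

We fix $a\in\mZ^r$, and a stability condition $\bs$ on $\bD$ as in Theorem \ref{thm:Li}. We write $\bZ$, $\bA$ and $\bm$ for its central charge, heart and mass. The letter $C$ denotes positive constants which may depend on $a$ but not on the objects considered.

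We measure the size of $E\in\sD$ by
\[
\|E\|:=\sum_{b=0}^N\dim\Hom^\bullet(T\otimes H^{-b},E)=|\mu(E)|,
\]
which is subadditive in exact triangles. The bundles $T\otimes H^{-b}$ classically generate $\sD$. Together with Serre duality, this gives for each fixed $A\in\sD$ a bound
\begin{equation}\label{eq:size}
\dim\Hom^\bullet(A,E)+\dim\Hom^\bullet(E,A)\leq C_A\|E\|.
\end{equation}
In particular $|w(E)|\leq C\|E\|$. We call a class of objects $E$ \emph{uniformly bounded} if the complexes $\mu(E)$ have their cohomology in a fixed finite range of degrees.

\subsection{Approximations by objects of $\sN$}
The following lemma replaces the adjoint functors in the usual gluing of $t$-structures.

\begin{lem}\label{lem:clean}
Fix $m\in\mZ$. For each $E\in\sD$ there are exact triangles
\begin{align*}
E'\to E\to N'&\quad\text{with }N'\in\sN^{\geq m},\ \Hom(E',\sN^{\geq m})=0,\\
N''\to E\to E''&\quad\text{with }N''\in\sN^{\leq m},\ \Hom(\sN^{\leq m},E'')=0.
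\end{align*}
If $E$ runs over a uniformly bounded class, then so do $E'$ and $E''$, and $\|E'\|+\|E''\|\leq C\|E\|$.
\end{lem}

\begin{proof}
We construct the first triangle; the second is obtained dually, with the order below reversed. Order the objects $S_{ij}[t]$, $t\leq-m$, by increasing $t$, then by decreasing $j$, and then arbitrarily in $i$. By Lemma \ref{lem:simple}, if $Q'$ precedes or equals $Q$ in this list, then $\Hom(Q,Q'[1])=0$ unless $Q'[1]=Q$.

We have $\Hom(E,S_{ij}[t])=0$ for $t\ll0$. Suppose that $\Hom(E,Q')=0$ for all $Q'$ preceding $Q$. Let $E_1$ be the fiber of the canonical map $E\to\widetilde Q:=\Hom(E,Q)^*\otimes Q$, and consider the exact sequence
\[
\Hom(\widetilde Q,Q')\to\Hom(E,Q')\to\Hom(E_1,Q')\to\Hom(\widetilde Q,Q'[1])\to\Hom(E,Q'[1]).
\]
If $Q'$ precedes or equals $Q$, then the first map is surjective and the last is injective. So $\Hom(E_1,Q')=0$. We replace $E$ by $E_1$ and pass to the next member of the list. After finitely many steps we obtain $E'$.

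Each step satisfies $\|E_1\|\leq C\|E\|$ by \eqref{eq:size}. For a uniformly bounded class, one finite part of the list serves for all $E$. This gives the last assertion.
\end{proof}

\begin{lem}\label{lem:compare}
Suppose that $\Hom(E,\sN^{\geq m})=0$ and $\Hom(\sN^{\leq m'},G)=0$. Then
\[
f_*\colon\Hom(E,G)\to\Hom(f_*E,f_*G)
\]
is injective if $m'\geq m-1$, and bijective if $m'\geq m$.
\end{lem}

\begin{proof}
We use Proposition \ref{prop:verdier}. Any morphism from $E$ to an object $M\in\sN$ factors through $\tau_{\leq m-1}M$. A morphism $E\to G$ killed by $f_*$ factors through $\sN$, hence through $\sN^{\leq m-1}$. This proves the injectivity.

A morphism $f_*E\to f_*G$ is represented by a roof $E\leftarrow E_1\to G$, where $E_1$ is the fiber of a morphism $E\to M$ with $M\in\sN$. The fiber of $E\to\tau_{\leq m-1}M$ maps to $E_1$ over $E$, so we may assume that $M\in\sN^{\leq m-1}$. If $m'\geq m$, the composite $M[-1]\to E_1\to G$ vanishes, and $E_1\to G$ factors through $E$.
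\end{proof}

\begin{defn}
An object $E\in\sD$ is \emph{reduced} if $\Hom(E,\sN^{\geq0})=0$ and $\Hom(\sN^{\leq0},E)=0$.
\end{defn}

\begin{prop}\label{prop:reduced}
For each $\bE\in\bD$ there is a reduced object $\rho_a(\bE)$ with $f_*\rho_a(\bE)\simeq\bE$, unique up to isomorphism. If $\bE\in\bA$, then $\|\rho_a(\bE)\|\leq C\,\bm(\bE)$.
\end{prop}

\begin{proof}
The uniqueness follows from Lemma \ref{lem:compare}. Given any $E$ with $f_*E\simeq\bE$, apply the first construction of Lemma \ref{lem:clean} and then the second, both with $m=0$. The second one does not destroy the vanishing achieved by the first, since $\Hom(N''[1],\sN^{\geq0})=0$. So the result is reduced.

For the estimate, it is enough to lift the objects $\bE\in\bA$ to a uniformly bounded class of objects $E$ with $\|E\|\leq C|\bE|$, by Lemma \ref{lem:clean} and Theorem \ref{thm:Li} (3). With $c$ as in that theorem, set
\[
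M_\infty:=\bE\otimes^{L}_{\sO_{\bX}}e\Lambda,\qquad M:=\tau_{\geq-c}M_\infty,\qquad E:=\mu^{-1}(M),
\]
where $\tau$ is the standard truncation. Since $M_\infty e=\bE$ has no cohomology below degree $-c$, we have $f_*E=Me=\bE$. Moreover, the cohomology sheaves of $M_\infty$ in degrees $<-c$ are killed by $e$, so they have finite support. Therefore
\[
H^t(\bX,M(b))=H^t(\bX,M_\infty(b))\quad\text{for }t\geq-c,
\]
while the left hand side vanishes for $t<-c$.

Choose a bounded complex $Q$ of sums of line bundles $\sO_{\bX}(p)$, and a morphism of complexes of $\sO_{\bX}$-modules $Q\to e\Lambda$ whose cone lies in degrees $\leq-2c-n-2$. Then $H^t(M_\infty(b))=H^t(\bE\otimes Q(b))$ for $t\geq-c$. Each $Q(b)$ is obtained from $\sO_{\bX},\dots,\sO_{\bX}(N)$ by finitely many shifts and cones. Hence $\|E\|=|M|\leq C|\bE|$.
\end{proof}

\subsection{The heart $\sA_a$}
Let $(\bD^{\leq0},\bD^{\geq0})$ be the $t$-structure with heart $\bA$. We define
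\begin{align*}
\sD^{\leq0}&:=\{E\mid f_*E\in\bD^{\leq0},\ \Hom(E,\sN^{\geq1})=0\},\\
\sD^{\geq0}&:=\{E\mid f_*E\in\bD^{\geq0},\ \Hom(\sN^{\leq-1},E)=0\}.
\end{align*}

\begin{prop}\label{prop:heart}
\begin{enumerate}
\item $(\sD^{\leq0},\sD^{\geq0})$ is a bounded $t$-structure on $\sD$. Its heart $\sA_a$ is mapped to $\bA$ by the exact functor $f_*$, with kernel $\sB$.
\item For $E\in\sA_a$, every subobject of $f_*E$ is the image of a subobject of $E$.
\item Each $E\in\sA_a$ has a largest subobject belonging to $\sB$, and $\sA_a$ is noetherian.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Lemma \ref{lem:compare} gives $\Hom(\sD^{\leq0},\sD^{\geq1})=0$. Let $E\in\sD$. By Proposition \ref{prop:verdier}, the morphism $\tau_{\leq0}f_*E\to f_*E$ lifts to a morphism $E_1\to E$. By the first triangle of Lemma \ref{lem:clean} with $m=1$, we may assume that $E_1\in\sD^{\leq0}$. Let $E_2$ be the cone of $E_1\to E$, and take the second triangle $N''\to E_2\to E_2''$ with $m=0$. Then $E_2''\in\sD^{\geq1}$. The fiber of $E\to E_2''$ is an extension of $N''$ by $E_1$, so it lies in $\sD^{\leq0}$. Thus we have a $t$-structure. It is bounded because the one on $\bD$ is bounded and all spaces $\Hom^\bullet$ in $\sD$ have finite dimension. By definition $f_*$ is $t$-exact, and the $t$-structure restricts to the given one on $\sN$.

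(2) Lift the inclusion of the subobject to a morphism $E_1\to E$ in $\sD$, and take the image of $H^0_{\sA_a}(E_1)\to E$.

(3) Take $N''\to E\to E''$ as in Lemma \ref{lem:clean} with $m=0$. Every morphism from an object of $\sB$ to $E$ factors through $N''$, hence through $H^0_{\sA_a}(N'')\in\sB$. The image of the latter is the required subobject. For an ascending chain $E_1\subset E_2\subset\cdots$ in $E$, the chain $f_*E_t$ becomes stationary, say from $t=t_0$. The objects $E_t/E_{t_0}$ then lie in the largest subobject of $E/E_{t_0}$ belonging to $\sB$, which has finite length.
\end{proof}

Note that $\rho_a(\bE)\in\sA_a$ for $\bE\in\bA$, and that an object of $\sA_a$ is reduced if and only if it has no nonzero subobject or quotient in $\sB$.

\begin{lem}\label{lem:estimate}
If $E\in\sA_a$ has no nonzero subobject in $\sB$, then $\|E\|\leq C\,\bm(f_*E)$. In particular, there is a constant $C_1$ such that $|w(E)|\leq C_1\bm(f_*E)$ for all such $E$.
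\end{lem}

\begin{proof}
We have $\Hom(\sN^{\leq0},E)=0$. Put $R=\rho_a(f_*E)$. By Lemma \ref{lem:compare}, there is a morphism $R\to E$ which becomes invertible under $f_*$. Its kernel lies in $\sB$, so it is zero. Filter the cokernel as in \eqref{eq:filt}, and let $R=R_0\subset R_1\subset\dots\subset R_k=E$ be the inverse images. Since $\Hom(S_{ij},R_j)=0$, we have an injection
\[
\Hom(S_{ij},R_j/R_{j-1})\hookrightarrow\Hom^1(S_{ij},R_{j-1}).
\]
By \eqref{eq:size}, the multiplicities $m_{ij}$ are at most $C\|R_{j-1}\|$. So $\|R_j\|\leq C\|R_{j-1}\|$, and we conclude by Proposition \ref{prop:reduced}.
\end{proof}

\subsection{The central charge}\label{sub:stab}
For $\varepsilon>0$ we define
\[
Z_\varepsilon(E):=\bZ(f_*E)-\varepsilon\,w(E).
\]
This factors through $N(X)$ and does not depend on $a$.

\begin{thm}\label{thm:stab}
For sufficiently small $\varepsilon>0$, the pair $\sigma_a:=(Z_\varepsilon,\sA_a)$ belongs to $\Stab(X)$. Its stable objects of phase $1$ are the objects $S_{ij}(a)$, and the objects $\rho_a(\bE)$ where $\bE$ is $\bs$-stable of phase $1$.
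\end{thm}

\begin{proof}
Assume that $\delta:=\varepsilon C_1\leq\frac16$.

\textbf{Step 1. $Z_\varepsilon$ is a stability function with the HN property.}
We have $\operatorname{Im}Z_\varepsilon\geq0$ on $\sA_a$. Let $0\neq E\in\sA_a$ satisfy $\operatorname{Im}Z_\varepsilon(E)=0$, so that $\bZ(f_*E)=-\bm(f_*E)$. Let $B\subset E$ be the largest subobject in $\sB$. Applying Lemma \ref{lem:estimate} to $E/B$, we obtain
\begin{equation}\label{eq:phase1}
-Z_\varepsilon(E)\geq(1-\delta)\,\bm(f_*E)+\varepsilon\,w(B)>0.
\end{equation}
Thus $Z_\varepsilon$ is a stability function. Since $\sA_a$ is noetherian and $\operatorname{Im}Z_\varepsilon$ has discrete image, HN filtrations exist \cite[Proposition 4.10]{MS}.

\textbf{Step 2. The support property.}
The Euler form is nondegenerate on $N(X)$. So by \eqref{eq:size} it suffices to show that $\|E\|\leq C|Z_\varepsilon(E)|$ for semistable $E\in\sA_a$, where $C$ may now depend on $\varepsilon$. If $E$ has phase $1$, this follows from \eqref{eq:phase1} and $\|E\|\leq C(\bm(f_*E)+w(B))$.

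Suppose that the phase is less than $1$, and put $m=\bm(f_*E)$. Then $E$ has no nonzero subobject in $\sB$, so Lemma \ref{lem:estimate} applies to all subobjects of $E$. Let $\bE_1\subset\dots\subset\bE_p=f_*E$ be the HN filtration for $\bs$. Lift each $\bE_t$ to a subobject $E_t\subset E$, with $E_p=E$. Then $Z_\varepsilon(E_t)-\bZ(\bE_t)$ is a real number of absolute value at most $\delta\,\bm(\bE_t)\leq\delta m$. By the semistability of $E$, the points $Z_\varepsilon(E_t)$ lie on or to the right of the segment from $0$ to $Z_\varepsilon(E)$.

Hence the convex polygon with vertices $0,\bZ(\bE_1),\dots,\bZ(\bE_p)$ is contained in the convex quadrilateral with vertices
\[
0,\qquad-\delta m,\qquad Z_\varepsilon(E)-\delta m,\qquad\bZ(\bE_p).
\]
The two have the side from $0$ to $\bZ(\bE_p)$ in common. Comparing the perimeters, we get $m\leq\delta m+|Z_\varepsilon(E)|+2\delta m$. Therefore $m\leq2|Z_\varepsilon(E)|$, and Lemma \ref{lem:estimate} gives the claim.

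\textbf{Step 3. The stable objects of phase $1$.}
These are the simple objects of $\sA_a$ on which $\operatorname{Im}Z_\varepsilon$ vanishes. Such an object either lies in $\sB$ or is reduced. By Proposition \ref{prop:heart} (2), a reduced object $E\in\sA_a$ is simple if and only if $f_*E$ is simple in $\bA$.
\end{proof}

Whenever we compare finitely many of the $\sigma_a$, we use a common $\varepsilon$. Since $\bs$ is $\Gamma$-invariant, the construction gives
\begin{equation}\label{eq:equiv}
g_*\sigma_a=\sigma_{g\cdot a}\qquad(g\in\Gamma).
\end{equation}

\section{The components of $\Aut\sD^b(X)\backslash\Stab(X)$}\label{sec:comp}

\subsection{Results}
For $\sigma\in\Stab(X)$ we set
\[
\Gamma(\sigma):=\{g\in\Gamma\mid\Psi g_*\sigma=\sigma\text{ for some numerically trivial }\Psi\in\Aut\sD^b(X)\}.
\]

\begin{thm}\label{thm:main}
Let $k\geq2$, and let $X$ be the Calabi--Yau manifold of dimension $2k+1$ defined in Section \ref{sec:geom}.
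\begin{enumerate}
\item $\Gamma(\sigma)$ depends only on the connected component of $\Aut\sD^b(X)\backslash\Stab(X)$ which contains the image of $\sigma$.
\item If $\sigma$ is a large volume stability condition on $X$, then $\Gamma(\sigma)=\Gamma$.
\item $\Gamma(\sigma_a)=\{g\in\Gamma\mid g\cdot a=a\}$ for every $a\in\mZ^{k+3}$.
\end{enumerate}
Consequently, the number of connected components of $\Aut\sD^b(X)\backslash\Stab(X)$ is at least the number of partitions of a set of $k+3$ elements. If the $a_i$ are not all equal, then no autoequivalence takes $\sigma_a$ into a component of $\Stab(X)$ containing a large volume stability condition.
\end{thm}

The lower bound is $52$ in dimension five and $203$ in dimension seven, and it tends to infinity with the dimension. The main step of the proof is the following proposition, which we prove in the next two subsections.

\begin{prop}\label{prop:rigid}
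If $\Psi\in\Aut\sD^b(X)$ is numerically trivial and $\Psi\sigma_b=\sigma_a$, then $a=b$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) By Lemma \ref{lem:fixed} applied to $\Psi g_*$, the set $\Gamma(\sigma)$ is constant on each component of $\Stab(X)$. Let $\Phi\in\Aut\sD^b(X)$. If $\Psi g_*$ fixes $\sigma$, then $\Phi\Psi g_*\Phi^{-1}$ fixes $\Phi\sigma$. This functor equals $\Psi'g_*$, where $\Psi'=\Phi\Psi g_*\Phi^{-1}g_*^{-1}$ is $\mC$-linear and numerically trivial. So $\Gamma(\Phi\sigma)=\Gamma(\sigma)$.

(2) The fibers of $X\to\mP(V)$ are hypersurfaces of dimension $\geq3$. They are all integral, since the non-integral hypersurfaces of degree $r$ in $\mP^{k+2}$ have codimension greater than $k$ and $F$ is general. The Picard group of the generic fiber is generated by $H$. Hence $\operatorname{Pic}X$ is generated by $L$ and $H$. So for any embedding $\iota\colon X\subset\mP^M$ and any $g\in\Gamma$, the conjugate embedding is given by the same line bundle.

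If $\iota$ is defined over $K$, then $g_*\sigma=\sigma$ by Theorem \ref{thm:Li} (4). The large volume stability conditions of Subsection 2.2 are, by definition, attached to embeddings defined over $K$, and the preceding paragraph shows that every very ample line bundle on $X$ has such an embedding. This proves (2).

(3) follows from \eqref{eq:equiv} and Proposition \ref{prop:rigid}.

Since $\Gamma\to\mathfrak S_r$ is surjective, $\Gamma(\sigma_a)$ determines the partition of $\{1,\dots,r\}$ into the level sets of $a$. The last two assertions follow.
\end{proof}

\begin{rem}
Let $Y$ be a smooth projective variety defined over $K$ such that $\Gamma$ acts trivially on $N(Y)$, and let $\Phi\colon\sD^b(Y)\to\sD^b(X)$ be any $\mC$-linear exact equivalence. The argument for (1) shows that $\Gamma(\Phi\sigma_Y)=\Gamma$. So for non-constant $a$, the component of $\sigma_a$ also misses the large volume stability conditions of all such Fourier--Mukai partners.
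\end{rem}

\subsection{The action of $\Psi$ on the exceptional loci}
Let $\Psi$ be as in Proposition \ref{prop:rigid}. We put $R_i(a):=\rho_a(\sO_{o_i})$, and we denote by $\sD_i$ the triangulated subcategory generated by $\sN_i$ and $\sO_{P_i}$. The objects of $\sD_i$ are supported on $P_i$, and $\sD_i$ contains $\sO_p$ for all $p\in P_i$. We may construct $R_i(a)$ from $\sO_{P_i}$ by Lemma \ref{lem:clean}, which then involves only objects of $\sN_i$. So $\sD_i$ is also generated by $\sN_i$ and $R_i(a)$.

We will use the Betti numbers $\beta_t:=\dim\Ext^t_{\bX}(\sO_{o_i},\sO_{o_i})$.

\begin{lem}\label{lem:betti}
The sequence $(\beta_t)_{t\geq0}$ is unbounded.
\end{lem}

\begin{proof}
The local ring at $o_i$ has embedding dimension $(k+1)^2$ and dimension $2k+1$. So a minimal presentation as a quotient of a regular local ring has at least $k^2\geq2$ relations. By the product decomposition of the Poincar\'e series of the residue field \cite[\S7.1]{Av}, the series $\sum\beta_tx^t$ dominates $(1-x^2)^{-2}$ coefficientwise.
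\end{proof}

\begin{lem}\label{lem:perm}
For all $i$ and $j$, we have $\Psi S_{ij}(b)\simeq S_{ij}(a)$ and $\Psi R_i(b)\simeq R_i(a)$.
\end{lem}

\begin{proof}
The functor $\Psi$ takes the $\sigma_b$-stable objects of phase $1$ bijectively to the $\sigma_a$-stable ones, and it preserves the polynomials $\chi(E\otimes H^t)$ and $\chi(E\otimes L^t)$.

\textbf{Step 1. The assertion holds up to a permutation $s\in\mathfrak S_r$.}
By Theorem \ref{thm:stab}, the stable objects of phase $1$ with $\chi(E\otimes H^t)=0$ are the $S_{ij}$. The polynomial $\chi(S_{ij}\otimes L^t)$ determines $j$. Moreover, $\Hom^1(S_{i',j+1},S_{ij})\neq0$ if and only if $i=i'$. So $\Psi S_{ij}(b)\simeq S_{s(i)j}(a)$ for a permutation $s$ independent of $j$.

By Theorem \ref{thm:stab} and Lemma \ref{lem:points}, the stable objects of phase $1$ with $\chi(E\otimes H^t)=1$ are the sheaves $\sO_x$ $(x\in U)$ and the objects $R_i$. The object $R_i$ is not orthogonal to $\sN_i$. Otherwise it would be orthogonal to $\sN$ on both sides by Serre duality, and Lemma \ref{lem:compare} would give $\dim\Hom^t(R_i,R_i)=\beta_t$ for all $t$, contrary to Lemma \ref{lem:betti}. All other objects in our list are orthogonal to $\sN_i$. Therefore $\Psi R_i(b)\simeq R_{s(i)}(a)$, and $\Psi$ permutes the sheaves $\sO_x$ with $x\in U$. In particular $\Psi\sD_i=\sD_{s(i)}$.

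\textbf{Step 2. $s$ is the identity.}
By Orlov's theorem, $\Psi$ is a Fourier--Mukai transform. Since $\Psi$ and $\Psi^{-1}$ permute the sheaves $\sO_x$ $(x\in U)$, the restriction of the kernel to $U\times X$ or to $X\times U$ is a line bundle on the graph of an automorphism $\psi$ of $U$ (see \cite[Corollaries 5.23 and 6.14]{Hu1} and their proofs). So there is a line bundle $M$ on $U$ with
\[
\Psi(E)|_U\simeq\psi_*(E|_U)\otimes M\qquad(E\in\sD).
\]
The complement of $U$ has codimension $\geq2$, so $\operatorname{Pic}U=\operatorname{Pic}X$. For a line bundle $A$, the determinant of $\Psi(A)$ is numerically equivalent to $A$. Taking $A=\sO_X$ shows that $M$ is numerically trivial. It follows that $\psi$ preserves the numerical class of every line bundle. In particular it preserves an ample class, so it extends to an automorphism of $X$. By Proposition \ref{prop:X} (3), $\psi(P_i)=P_i$.

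The support of the kernel is closed, so it contains the graph of $\psi$ in $X\times X$. For $p\in P_i$, the support of $\Psi(\sO_p)$ therefore contains $\psi(p)\in P_i$. Since $\Psi(\sO_p)\in\sD_{s(i)}$, we conclude that $s(i)=i$.
\end{proof}

\subsection{Calculations at a singular point}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
Suppose that $h:=2(a_i-b_i)\neq0$ for some $i$. Replacing $\Psi$ by its inverse and exchanging $a$ and $b$ if necessary, we may assume that $h>0$. We use the $t$-structure on $\sN$ attached to $b$, and we write $S_j=S_{ij}(b)$ and $R=R_i(b)$. By Lemma \ref{lem:perm},
\[
\Psi S_j\simeq S_j[h],\qquad f_*\Psi R\simeq f_*R\simeq\sO_{o_i}.
\]
For $u\geq0$, the object $\Psi^uR$ lies in $\sD_i$, so it is orthogonal to $\sN_{i'}$ for $i'\neq i$. Also $\Hom^t(\Psi^uR,S_j)=\Hom^{t-hu}(R,S_j)$ vanishes for $t\leq hu$, since $R$ is reduced. Thus
\begin{equation}\label{eq:orth}
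\Hom(\Psi^uR,\sN^{\geq-hu})=0,\qquad\Hom(\sN^{\leq-t},R[t])=0\quad(t\in\mZ).
\end{equation}

By \eqref{eq:orth} and Lemma \ref{lem:compare}, an isomorphism $f_*\Psi R\simeq f_*R$ lifts to a morphism $\Psi R\to R$. Its cone $G$ lies in $\sN$ and is supported on $P_i$. So $G$ is an iterated extension of finitely many objects $Q_1,\dots,Q_p$, each of which is a shift of some $S_j$. Applying the powers of $\Psi$, we obtain exact triangles
\begin{equation}\label{eq:tower}
\Psi^{u+1}R\to\Psi^uR\to\Psi^uG\qquad(u\geq0),
\end{equation}
where $\Psi^uG$ is an iterated extension of $Q_1[hu],\dots,Q_p[hu]$. In particular $f_*\Psi^uR\simeq\sO_{o_i}$ for all $u\geq0$.

Fix $t\geq0$ and take $u$ with $hu\geq t$. By \eqref{eq:orth} and Lemma \ref{lem:compare}, we have $\beta_t=\dim\Hom^t(\Psi^uR,R)$. The triangles \eqref{eq:tower} now give
\begin{align*}
\beta_t&\leq\dim\Hom^t(R,R)+\sum_{\alpha=1}^p\sum_{v=0}^{u-1}\dim\Hom^{t+1-hv}(Q_\alpha,R)\\
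&\leq\dim\Hom^\bullet(R,R)+\sum_{\alpha=1}^p\dim\Hom^\bullet(Q_\alpha,R).
\end{align*}
For the second inequality we used that the degrees $t+1-hv$ are pairwise distinct, which holds because $h\neq0$. The last expression is finite and independent of $t$. This contradicts Lemma \ref{lem:betti}.
\end{proof}

The proof of Theorem \ref{thm:main} is now complete.

\begin{rem}
For $k=1$ the points $o_i$ are ordinary double points, and the numbers $\beta_t$ are bounded. In that case $\sN_i$ is generated by the spherical object $\sO_{P_i}(-1)$, and its twist does act on $\sN_i$ as the shift $[-2]$. This is the point at which dimension three differs from the higher odd dimensions.
\end{rem}

\end{document}
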